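\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand\bE{\mathbb E}
\newcommand\bP{\mathbb P}
\newcommand\bR{\mathbb R}
\newcommand\bZ{\mathbb Z}
\newcommand\cA{\mathcal A}
\newcommand\eps{\varepsilon}
\newcommand\HS{\mathrm{HS}}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\QAut}{QAut}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\title{Generic quantum rigidity of Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

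\begin{document}
\maketitle

\begin{abstract}
We show that the coherent algebra of a random Cayley graph or digraph on an arbitrary group of large order $n$ is as big as it can be, outside an event of probability $\exp(-n/\log^9 n)$. It follows that almost all Cayley graphs on a group have no quantum symmetry, unless the group is generalized dicyclic or $\bZ_4\times\bZ_2^m$, in which case every one of them does.

For ordinary automorphisms, this proves the conjectures of Babai, Godsil, Imrich and Lov\'asz on regular representations without the classification of finite simple groups. It also raises the exponent in the error term from roughly $n^{0.499}$ to $n^{1-o(1)}$, which is optimal up to the $o(1)$.
\end{abstract}

\section*{Introduction}

A space of real square matrices is a \emph{coherent algebra} \cite{hig} if it contains the identity and the all-ones matrix and is closed under transposition, matrix multiplication and entrywise multiplication. The adjacency matrix of any graph generates such an algebra. Consider the Cayley digraph $\Cay(\Gamma,S)$ of a finite group, whose arcs are the pairs $(x,y)$ with $x^{-1}y\in S$. Its coherent algebra consists of translation-invariant matrices, and amounts to an older structure \cite[Chapter IV]{wie}.

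\begin{definition}\label{def.schur}
A \emph{Schur ring} over $\Gamma$ is a subspace of $\bR^\Gamma$ that contains $\delta_1$ and the constants and is closed under pointwise multiplication, convolution, and the flip $\check f(x)=f(x^{-1})$. We write $\cA(S)$ for the smallest Schur ring containing the indicator function $1_S$.
\end{definition}

A subset or function is called \emph{symmetric} if it is invariant under the flip. Symmetric subsets give the undirected Cayley graphs.

The coherent algebra of a graph is preserved by its quantum automorphism group. Lupini, Man\v{c}inska and Roberson \cite{lmr} used this to show that a random graph has trivial quantum automorphism group. Chirvasitu \cite{chi} carried the method over to compact metric measure spaces, with Baire category in place of probability. Both arguments show that the coherent algebra generically separates all pairs of points, so neither says anything about homogeneous spaces.

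Yet homogeneous graphs have been the main examples of the theory since \cite{ban,bb}, and deciding which of them have quantum symmetry is a long-standing problem. The results on it concern small orders or particular families, such as circulants of prime order \cite{bbc,mar} and distance-transitive graphs \cite{sch-dt}. Our goal is the following homogeneous counterpart of generic rigidity, uniformly over all finite groups.
\begin{equation}\label{eq.princ}
\text{Almost all Cayley graphs have no quantum symmetry.}
\end{equation}

Throughout, $n=|\Gamma|$ and
\[
\theta_n:=\exp\left(-n/\log^9 n\right).
\]
The statement about coherent algebras is as follows (see Theorem \ref{th.coh}).

\begin{theorem}\label{th.coh-init}
There is an absolute constant $n_0$ such that the following hold for every group $\Gamma$ of order $n\ge n_0$.
\begin{enumerate}
\item[(a)] $\cA(S)=\bR^\Gamma$ for all but a proportion $\theta_n$ of the subsets $S\subseteq\Gamma$.
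\item[(b)] $\cA(S)$ contains every symmetric function, for all but a proportion $\theta_n$ of the symmetric subsets $S\subseteq\Gamma$.
\end{enumerate}
\end{theorem}

Say that $\Gamma$ is \emph{of dicyclic type} if it has an abelian subgroup $A$ of index two and an element $t\notin A$ of order four with $tat^{-1}=a^{-1}$ for all $a\in A$. These are the generalized dicyclic groups together with the groups $\bZ_4\times\bZ_2^m$. They turn out to be the only obstruction to \eqref{eq.princ}.

\begin{theorem}\label{th.q-init}
Let $\Gamma$ be a group of order $n\ge n_0$.
\begin{enumerate}
\item[(a)] For all but a proportion $\theta_n$ of the subsets $S$, the quantum automorphism group of $\Cay(\Gamma,S)$ is $\Gamma$, acting by left translations.
\item[(b)] The same is true for symmetric subsets, if $\Gamma$ is neither abelian nor of dicyclic type.
\item[(c)] If $\Gamma$ is abelian and not of dicyclic type, then for all but a proportion $\theta_n$ of the symmetric subsets the quantum automorphism group is the ordinary group of maps $x\mapsto a\pm x$.
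\item[(d)] If $\Gamma$ is of dicyclic type, then every undirected Cayley graph on $\Gamma$ has quantum symmetry.
\end{enumerate}
\end{theorem}

The groups in (d) carry few graphs, so \eqref{eq.princ} also holds when one counts all Cayley graphs on $n$ vertices up to isomorphism (Corollary \ref{cor.unl}).

The classical versions of (a) and (b) are conjectures of Babai, Godsil, Imrich and Lov\'asz, recorded in \cite{bg}. They were proved by Morris and Spiga \cite{ms} for digraphs and by Xia and Zheng \cite{xz} for graphs. Those proofs depend on the classification of finite simple groups, and bound the exceptional proportion by $\exp(-cn^{0.499}/\log^3n)$. Theorem \ref{th.q-init} gives a classification-free proof with a much smaller error. The exponent cannot be improved beyond a multiple of $n$ for any group, since the empty set is exceptional. For the ordinary automorphism groups of Cayley graphs on abelian and generalized dicyclic groups, exponential bounds were already known \cite{dsv,msv}.

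The quantum statements do not follow from the classical ones, as even an asymmetric graph may have quantum symmetry \cite{drs}. The closest precursor of Theorem \ref{th.coh-init} known to us is the work of Verbitsky and Zhukovskii \cite{vz}, who treat cyclic groups by counting walks and obtain a polynomially small error.

The proof cannot enumerate overgroups of $\Gamma$, because a Schur ring need not come from a group. It is instead a compression argument. We construct inside $\cA(S)$ a few sparse functions that behave like random noise under convolution. They depend on $S$ so stably that isoperimetry in the discrete cube makes them available for all but very few $S$. Being sparse, they are cheap to describe. If $\cA(S)$ fails to separate many pairs of elements, then these functions and a small sample of the pairs force a linear number of independent linear equations on $S$. This saves more information than the description costs.

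Section \ref{se.prel} sets up notation and quotes the probabilistic inequalities we need. The sparse functions are constructed in Section \ref{se.sparse}. Section \ref{se.main} proves the two theorems, and ends by showing that a generic Cayley digraph is determined by its quantum isomorphism class.

\section{Preliminaries}\label{se.prel}

\subsection{Quantum automorphism groups}

A \emph{magic unitary} is a square matrix of projections in a non-zero unital $C^*$-algebra whose rows and columns all sum to $1$. The entries of any one row or column are then mutually orthogonal, and the matrix is unitary.

Following \cite{ban}, the quantum automorphism group $\QAut(X)$ of a finite graph or digraph is defined by the universal $C^*$-algebra generated by the entries of a magic unitary commuting with the adjacency matrix. If that algebra is commutative then $\QAut(X)=\Aut(X)$. Otherwise $X$ is said to have \emph{quantum symmetry}.

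The link with coherent algebras is the following observation, for which see \cite{lmr}.

\begin{lemma}\label{le.magic}
Let $u$ be a magic unitary and $A,B$ real matrices. Then $Bu=uA$ if and only if $u_{yx}u_{y'x'}=0$ whenever $B_{yy'}\ne A_{xx'}$. The set of such pairs $(B,A)$ is closed under linear combinations, transposition and both products.

In particular, if $u$ commutes with $A$ then it commutes with the coherent algebra generated by $A$.
\end{lemma}
\begin{proof}
We have
\[
u_{yx}(Bu-uA)_{yx'}u_{y'x'}=(B_{yy'}-A_{xx'})u_{yx}u_{y'x'},
\]
and summing over $x$ and $y'$ returns $(Bu-uA)_{yx'}$. This proves the criterion. The criterion gives closure under entrywise products and, on taking adjoints, under transposition. The rest is clear.
\end{proof}

\subsection{Schur rings and random subsets}

We equip $\bR^\Gamma$ with the usual inner product and norm $\|\cdot\|$, and write $*$ for convolution. For $f\in\bR^\Gamma$ let $\lambda(f)$ be the matrix $(f(x^{-1}y))_{x,y}$. Then
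\[
\lambda(f*g)=\lambda(f)\lambda(g),\qquad \lambda(\check f)=\lambda(f)^T,\qquad \|\lambda(f)\|_\HS=\sqrt n\,\|f\|,
\]
and the coherent algebra of $\Cay(\Gamma,S)$ is $\lambda(\cA(S))$. Loops are allowed, but they are immaterial: adding $1$ to $S$ or removing it does not change $\cA(S)$.

A Schur ring $\cA$ consists of all functions constant on the classes of an equivalence relation $\approx$ on $\Gamma$. Hence $\varphi\circ f\in\cA$ for all $f\in\cA$ and all $\varphi:\bR\to\bR$. Note also that $x\approx y$ implies $x^{-1}\approx y^{-1}$.

We handle two models at once. In the \emph{directed model} the \emph{cell} of $x$ is $[x]=\{x\}$, and in the \emph{undirected model} it is $[x]=\{x,x^{-1}\}$. In either case:
\begin{itemize}
\item $V\subseteq\bR^\Gamma$ is the space of functions constant on cells, and $P$ is the orthogonal projection onto $V$. Every Schur ring is invariant under $P$.
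\item $\Omega$ is the set of $\pm1$-valued functions in $V$. It is a discrete cube of dimension at most $n$, with uniform probability $\bP$ and Hamming distance $d$ (the number of cells on which two functions differ).
\item We encode $S$ by $s=2\cdot 1_S-1\in\Omega$ and write $\cA_s=\cA(S)$.
\end{itemize}

For $x,y$ in different cells, define
\[
D_{x,y}:=P(\delta_x-\delta_y),\qquad T_{x,y}:V\to V,\quad T_{x,y}f:=P(D_{x,y}*f).
\]
The function $D_{x,y}$ is supported on $[x]\cup[y]$, has $\ell^1$ norm $2$, and satisfies $1\le\|D_{x,y}\|^2\le2$. In particular $T_{x,y}$ has operator norm at most $2$.

\begin{lemma}\label{le.T}
Let $T=T_{x,y}$.
\begin{enumerate}
\item[(a)] If $x\approx y$ for a Schur ring $\cA$, then $Tf\perp\cA$ for all $f\in\cA\cap V$.
\item[(b)] $\sum_c\|T1_c\|^2\ge n/8$, where $c$ runs over the cells.
\end{enumerate}
\end{lemma}
\begin{proof}
For $h\in\cA$ we have $\langle Tf,h\rangle=\langle\delta_x-\delta_y,P((Ph)*\check f)\rangle=0$. This is (a).

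In the directed model the sum in (b) equals $2n$. In the undirected model put $D=D_{x,y}$ and $e_g=\delta_g+\delta_{g^{-1}}$, so that $2Te_g=D*e_g+e_g*D$. Since $\sum_g\|Te_g\|^2\le4\sum_c\|T1_c\|^2$ and $\|D\|\ge1$, it suffices to prove that
\[
\bE_{g\in\Gamma}\|D*e_g+e_g*D\|^2\ge2\|D\|^2.
\]
By Plancherel's formula we can check this in each irreducible unitary representation $\rho$ separately. Let $k$ be its dimension and $\nu$ its Frobenius--Schur indicator. The matrices $B=\rho(D)$ and $E_g=\rho(e_g)$ are Hermitian.

Schur's lemma gives $\bE_g\,\rho(g)B\rho(g)^{-1}=(\tr B/k)I$ and $\bE_g\,\rho(g^2)=(\nu/k)I$. Writing $ghg=(gh)^2h^{-1}$ and using $\check D=D$, we also get $\bE_g\,\rho(g)B\rho(g)=(\nu/k)B$. Therefore
\begin{align*}
\bE_g\|BE_g+E_gB\|_\HS^2&=2\,\bE_g\tr(B^2E_g^2)+2\,\bE_g\tr(BE_gBE_g)\\
&=4\Big(1+\frac{2\nu}k\Big)\|B\|_\HS^2+\frac{4(\tr B)^2}k.
\end{align*}
This is at least $2\|B\|_\HS^2$ if $\nu\ge0$ or $k\ge4$. The only other case is $\nu=-1$, $k=2$. Then $\rho(\Gamma)\subseteq SU(2)$, so all $E_g$ are scalar. Hence so is $B$, and the last term equals $4\|B\|_\HS^2$.
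\end{proof}

\subsection{Probabilistic tools}

We use four standard results.

\begin{enumerate}
\item[(P1)] \emph{Isoperimetry}, a consequence of the bounded differences inequality \cite{mcd}. If $\Xi\subseteq\Omega$ and $\bP(\Xi)\ge1/2$, then $\bP(d(s,\Xi)\ge t)\le2e^{-t^2/n}$ for all $t\ge0$.

\item[(P2)] \emph{Matrix Rademacher series} \cite{tro}. For real $n\times n$ matrices $B_i$ and independent uniform signs $\xi_i$,
\[
\bP\Big(\Big\|\sum_i\xi_iB_i\Big\|_{\rm op}\ge t\Big)\le2n\,e^{-t^2/(2v)},\qquad\text{where } v=\sum_i\|B_i\|_{\rm op}^2.
\]

\item[(P3)] \emph{Normal approximation} \cite{br}. Let $W$ be a sum of $m$ random variables, each bounded by $1$, with a dependency graph of maximal degree at most $\Delta\ge1$. Let $\sigma^2$ be the variance of $W$. Then the distribution function of $(W-\bE W)/\sigma$ is uniformly within $O((m\Delta^2/\sigma^3)^{1/2})$ of the standard normal one.

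\item[(P4)] \emph{Odlyzko's bound} \cite{odl}. A subspace of $V$ of codimension $r$ contains at most a proportion $2^{-r}$ of $\Omega$. (Its vectors are determined by their values on $\dim V-r$ suitable cells.)
\end{enumerate}

We also use the elementary fact that $0\le A\le B$ implies $\|A\|_\HS\le\|B\|_\HS$. All asymptotic notation refers to $n\to\infty$ and is uniform in $\Gamma$ and in the model.

\section{Sparse elements}\label{se.sparse}

Fix the parameters
\[
\ell=\log n,\qquad J=\lfloor\ell^{1.05}\rfloor,\qquad\eps=\ell^{-1.1}.
\]
What matters about them is that $J/\ell\to\infty$ and $J\eps\log(1/\eps)\to0$. The index $j$ always runs over $0,\dots,J-1$.

This section proves the following approximation result. The functions $H_j$ are pseudorandom, while the nearby functions $K_j$ lie in the Schur ring and have a short description.

\begin{theorem}\label{th.sparse}
There are absolute constants $c_0,C_0>0$ with the following property. For large $n$ and all $s\in\Omega$ outside a set of probability at most $\theta_n/2$, there are $H_j\in V$ and $K_j\in V\cap\cA_s$ such that
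\begin{enumerate}
\item[(i)] the $H_j$ have disjoint supports, and $\sum_j\|H_j*\check H_j\|^2\le C_0J\eps^2n^2$;
\item[(ii)] $\|T_{x,y}H_j\|^2\ge c_0\eps n$ for all $j$ and all $x,y$ in different cells;
\item[(iii)] $\sum_j\|K_j-H_j\|^2\le c_0J\eps n/16$;
\item[(iv)] the tuple $(K_j)_j$ belongs to a list of $e^{o(n)}$ tuples that does not depend on $s$.
\end{enumerate}
\end{theorem}

We start from the symmetric function $w=n^{-1/2}s*\check s$, that is,
\begin{equation}\label{eq.w}
w(x)=\frac1{\sqrt n}\sum_{y\in\Gamma}s(y)s(x^{-1}y).
\end{equation}
Each cell is involved in at most four of the summands. Changing $s$ on one cell therefore changes $w(x)$ by at most $8/\sqrt n$.

We also need a spectral truncation of $w$. Put $B=\lambda(s)/\sqrt n$, so that $\lambda(w)=\sqrt n\,BB^T$. Define $\tilde w$ through functional calculus by
\[
\lambda(\tilde w)=\sqrt n\,\min(BB^T,9\ell).
\]
The right hand side is a polynomial in $BB^T$, so $\tilde w$ is a well-defined symmetric element of $\cA_s$.

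Fix a smooth function $\psi:\bR\to[0,1]$ supported in $(0,3)$ and equal to $1$ on $[1,2]$. Let $f_j(t)=\psi(t/\eps-3j)$. These functions have disjoint supports, contained in $[0,1]$ for large $n$, and their $k$-th derivatives are $O(\eps^{-k})$ for $k\le4$. Using pointwise products, set
\[
F_j=F_j(s):=s\cdot(f_j\circ w),\qquad G_j=G_j(s):=s\cdot(f_j\circ\tilde w).
\]
Both lie in $V\cap\cA_s$. The first is suited to computing moments, and the second depends stably on $s$.

\begin{lemma}\label{le.stable}
Outside an event of probability at most $2n^{-5/4}$ we have $G_j=F_j$ for all $j$. Moreover, there is $\Lambda=O(\sqrt\ell/\eps)$ such that for all $s,s'\in\Omega$
\[
\|G_j(s)-G_j(s')\|\le\Lambda\sqrt{d(s,s')}.
\]
\end{lemma}
\begin{proof}
Apply (P2) to $\lambda(s)=\sum_cs(c)\lambda(1_c)$, for which $v\le2n$. It gives $\|B\|_{\rm op}\le3\sqrt\ell$, and hence $\tilde w=w$, outside an event of probability at most $2n^{-5/4}$.

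Let $A,A'$ be real symmetric matrices with orthonormal eigenvectors $a_i,a_k'$ and eigenvalues $\alpha_i,\alpha_k'$. For any function $\varphi$,
\[
\|\varphi(A)-\varphi(A')\|_\HS^2=\sum_{i,k}(\varphi(\alpha_i)-\varphi(\alpha_k'))^2\langle a_i,a_k'\rangle^2.
\]
So an $L$-Lipschitz function acts as an $L$-Lipschitz map for the Hilbert--Schmidt norm. We apply this to $\varphi(t)=\min(t^2,9\ell)$, for which $L=6\sqrt\ell$, and to the matrices
$\left(\begin{smallmatrix}0&B\\B^T&0\end{smallmatrix}\right)$
attached to $s$ and $s'$. The upper left blocks give
\[
\|\tilde w(s)-\tilde w(s')\|\le6\sqrt{2\ell}\,\|s-s'\|.
\]
The claim follows, because $f_j$ is $O(1/\eps)$-Lipschitz and $\|s-s'\|^2\le8d(s,s')$.
\end{proof}

The factor $s$ in the definition of $F_j$ produces cancellation. Suppose that $r\le4$ and that some cell occurs an odd number of times among $[x_1],\dots,[x_r]$. Changing $s$ on that cell reverses the sign of $\prod_is(x_i)$, while it changes each $f_j(w(x_i))$ by $O(\eps^{-1}n^{-1/2})$. Hence
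\begin{equation}\label{eq.odd}
\bE\,F_j(x_1)\cdots F_j(x_r)=O(\eps^{-1}n^{-1/2}).
\end{equation}

\begin{lemma}\label{le.mom}
We have $\bE|\supp F_j|=O(\eps n)$. There is an absolute constant $c_1>0$ such that, for large $n$, $\bE\|T_{x,y}F_j\|^2\ge c_1\eps n$ for all $j$ and all $x,y$ in different cells.
\end{lemma}
\begin{proof}
Call $z\in\Gamma$ \emph{regular} if $z\ne1$ and $z$ has at most $n^{1/4}$ square roots. This depends only on the cell of $z$, and all but $n^{3/4}+1$ elements are regular.

Let $z$ be regular. The two factors of a summand $s(y)s(z^{-1}y)$ of $\sqrt n\,w(z)$ can belong to the same cell only if $y^2=z$. So at most $n^{1/4}$ summands are constant, and the others have mean zero. Two of the latter are equal if they involve the same pair of cells, and are uncorrelated otherwise. Thus $w(z)$ has mean $O(n^{-1/4})$ and variance between $1/2$ and $4$.

Joining summands that share a cell gives a dependency graph of degree at most $6$. By (P3), the distribution function of $w(z)$ is within $O(n^{-1/4})=o(\eps)$ of a normal one with the same mean and variance. Consequently
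\[
\bP(F_j(z)\ne0)=O(\eps),\qquad\bE F_j(z)^2\ge c_2\eps
\]
for an absolute constant $c_2>0$. The first claim follows.

For the second, write $T=T_{x,y}$ and expand:
\[
\bE\|TF_j\|^2=\sum_{c,c'}\langle T1_c,T1_{c'}\rangle\,\bE\,F_j(c)F_j(c').
\]
The inner products are at most $8$ in absolute value, and for each $c$ only $O(1)$ of them are non-zero. By \eqref{eq.odd}, the terms with $c\ne c'$ contribute $O(\sqrt n/\eps)$. By Lemma \ref{le.T}(b), the terms with $c=c'$ contribute at least $c_2\eps\,(n/8-8(n^{3/4}+1))$.
\end{proof}

\begin{lemma}\label{le.conc}
We have $\bE\|F_j\|^4=O(\eps^2n^2)$. With probability $1-o(1)$, the inequality $\|T_{x,y}F_j\|^2\ge c_1\eps n/2$ holds simultaneously for all $j$ and all $x,y$ in different cells.
\end{lemma}
\begin{proof}
Let $T$ be the identity or one of the $T_{x,y}$, and let $\mu$ be a median of $\|TG_j\|$. By (P1), outside an event of probability $4e^{-\sqrt n}$ the point $s$ is within distance $n^{3/4}$ of both $\{\|TG_j\|\le\mu\}$ and $\{\|TG_j\|\ge\mu\}$. For such $s$, Lemma \ref{le.stable} gives
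\begin{equation}\label{eq.med}
\big|\,\|TG_j\|-\mu\,\big|\le2\Lambda n^{3/8}=o(\sqrt{\eps n}).
\end{equation}
The variables $\|TG_j\|$ and $\|TF_j\|$ are bounded by $2\sqrt n$, and agree outside an event of probability $2n^{-5/4}$. It follows that
\[
(\bE\|TF_j\|^p)^{1/p}=\mu+o(\sqrt{\eps n})\qquad\text{for }p=2,4.
\]
When $T$ is the identity, this and $\bE\|F_j\|^2\le\bE|\supp F_j|=O(\eps n)$ give the first claim.

When $T=T_{x,y}$, Lemma \ref{le.mom} gives $\mu^2\ge(c_1-o(1))\eps n$. The second claim follows from \eqref{eq.med} and a union bound over at most $n^2J$ triples $(x,y,j)$.
\end{proof}

The next estimate says that, under convolution, $F_j$ behaves like a function with independent signs.

\begin{lemma}\label{le.energy}
$\bE\|F_j*\check F_j\|^2=O(\eps^2n^2)$.
\end{lemma}
\begin{proof}
Drop the index $j$. We have
\[
\|F*\check F\|^2=\sum_{x_1x_2^{-1}=x_3x_4^{-1}}F(x_1)F(x_2)F(x_3)F(x_4).
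\]
Any three of the $x_i$ can be chosen freely and determine the fourth. We sort the $n^3$ quadruples into three classes.

\medskip\noindent
{\bf (1) Every cell occurs an even number of times.} There are three ways of pairing the indices, and cells have at most two elements. These terms add up to at most $12\|F\|^4$, which has expectation $O(\eps^2n^2)$ by Lemma \ref{le.conc}.

\medskip\noindent
{\bf (2) The remaining quadruples that satisfy a relation $x_i=x_k^{\pm1}$ or $x_h=x_i^{\pm1}x_k^{\pm1}$, with $i\ne k$ and $h$ arbitrary.} Each such relation involves at most three of the variables, and determines one of them in terms of the others. So there are $O(n^2)$ such quadruples. By \eqref{eq.odd} they contribute $O(n^{3/2}/\eps)$ in expectation.

\medskip\noindent
{\bf (3) All other quadruples.} The four cells are distinct, and no summand in the expression \eqref{eq.w} for any $w(x_h)$ involves two of them. Condition on the values of $s$ on all other cells. Each $w(x_h)$ becomes an affine function of the signs $\sigma_i=s(x_i)$, with linear coefficients of absolute value at most $4/\sqrt n$.

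Thus $\Phi(\sigma)=\prod_hf(w(x_h))$ extends smoothly to $[-1,1]^4$, and
\[
\partial_1\partial_2\partial_3\partial_4\Phi=O(\eps^{-4}n^{-2}).
\]
The conditional expectation of $\sigma_1\sigma_2\sigma_3\sigma_4\Phi(\sigma)$ is the average of this derivative over $[-1,1]^4$. The class therefore contributes $O(n/\eps^4)$.

\medskip
The contributions of (2) and (3) are both $o(\eps^2n^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.sparse}]
Put $c_0=c_1/2$. By the four lemmas and Markov's inequality, there is an absolute constant $C_0$ such that, for large $n$, the following conditions define a set $\Xi\subseteq\Omega$ of probability at least $1/2$. For $s_0\in\Xi$ and $H_j:=F_j(s_0)$, we require that
\begin{itemize}
\item $H_j=G_j(s_0)$ for all $j$;
\item (i) and (ii) hold;
\item $\sum_j|\supp H_j|\le C_0J\eps n$.
\end{itemize}

Fix a constant $\eta\in(0,1)$ with $(4+C_0)\eta^2\le c_0/16$, and let $t=\eta^2\eps n/\Lambda^2$. By (P1),
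\[
\bP(d(s,\Xi)\ge t)\le2\exp\left(-\eta^4\eps^2n/\Lambda^4\right)\le2\exp\left(-cn/\ell^{8.6}\right)
\]
for some constant $c>0$. This is at most $\theta_n/2$ for large $n$.

Now let $d(s,s_0)<t$ with $s_0\in\Xi$. Take $H_j=F_j(s_0)$ and $G_j=G_j(s)$. Lemma \ref{le.stable} gives $\|G_j-H_j\|^2\le\eta^2\eps n$. Define $K_j$ by rounding the values of $G_j$ to a nearest multiple of $\eta$, with a fixed rule for ties. Then $K_j\in V\cap\cA_s$.

On $\supp H_j$ we have $|K_j-H_j|\le|G_j-H_j|+\eta/2$. Elsewhere we have $|K_j-H_j|=|K_j|\le2|G_j|=2|G_j-H_j|$. Hence
\[
\|K_j-H_j\|^2\le4\eta^2\eps n+\eta^2|\supp H_j|,
\]
and summing over $j$ gives (iii).

At a point of $\supp K_j\setminus\supp H_j$ we must have $|G_j-H_j|\ge\eta/2$, so there are at most $4\eps n$ such points. The tuple $(K_j)_j$ is therefore a function on a set of size $Jn$, with at most $(C_0+4)\eps Jn$ non-zero values, all taken from a fixed finite set. The number of such functions is $\exp(O(Jn\eps\log(1/\eps)))=e^{o(n)}$. This is (iv).
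\end{proof}

\section{Coherent algebras of random Cayley graphs}\label{se.main}

In the notation of Section \ref{se.prel}, the two parts of Theorem \ref{th.coh-init} become a single statement.

\begin{theorem}\label{th.coh}
In either model, $\bP(V\subseteq\cA_s)\ge1-\theta_n$ for large $n$.
\end{theorem}
\begin{proof}
Let $\kappa=1/2000$, and let $\approx$ be the equivalence relation of $\cA_s$. Call $s$ \emph{crowded} if there are $m\ge\kappa n$ pairs $x_i\approx y_i$ whose $2m$ cells are all distinct.

\medskip\noindent
{\bf (1) If $s$ is not crowded, then $V\subseteq\cA_s$.}

Call two cells \emph{related} if they contain equivalent elements. This is an equivalence relation. If a cell $c$ is related only to itself, then $1_c\in\cA_s$. Let $Z$ be the union of all the other cells. We must show that $Z$ is empty.

A class of $k\ge2$ related cells supplies at least $k/3$ disjoint pairs. So $Z$ consists of fewer than $3\kappa n$ cells, and $|Z|\le6\kappa n$.

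If $Z\ne\emptyset$, choose $x\approx y$ in different cells and let $T=T_{x,y}$. For a cell $c$ outside $Z$, Lemma \ref{le.T}(a) shows that $T1_c\in V$ vanishes off $Z$. So if $T1_c\ne0$, then $D_{x,y}*1_c$ is non-zero somewhere on $Z$. This forces $c$ to meet the set $([x]\cup[y])^{-1}Z$, which has at most $24\kappa n$ elements.

In all, $T1_c\ne0$ for at most $27\kappa n$ cells. Since $\|T1_c\|^2\le8$, Lemma \ref{le.T}(b) gives $1/8\le216\kappa$, which is false.

\medskip\noindent
{\bf (2) A crowded $s$ as in Theorem \ref{th.sparse} satisfies many linear equations.}

Take pairs $(x_i,y_i)$, $1\le i\le m$, as in the definition, and take $H_j,K_j$ from Theorem \ref{th.sparse}. Write $D_i=D_{x_i,y_i}$ and $T_i=T_{x_i,y_i}$. For $I\subseteq\{1,\dots,m\}$, consider three matrices with rows indexed by the pairs $(i,j)$, $i\in I$:
\[
M\text{ has rows }T_iK_j,\qquad M_0\text{ has rows }T_iH_j,\qquad M_1\text{ has rows }D_i*H_j.
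\]
By Lemma \ref{le.T}(a), $s$ is orthogonal to every row of $M$. We claim that $I$ can be chosen so that
\begin{equation}\label{eq.rank}
|I|\le2n/J\qquad\text{and}\qquad\rank M\ge c_3n,
\end{equation}
for an absolute constant $c_3>0$.

Let $W_i$ be the $J\times n$ matrix with rows $D_i*H_j$. The $H_j$ are mutually orthogonal, convolution with $D_i$ has norm at most $2$, and $\|H_j\|^2=(H_j*\check H_j)(1)$. Hence, by (i),
\[
\|W_iW_i^T\|_\HS^2\le16\sum_j\|H_j\|^4\le16C_0J\eps^2n^2.
\]
Next let $Q$ be the $m\times n$ matrix with rows $D_i$. These rows have disjoint supports, so $Q^TQ\le2$. Using (i) and the Cauchy--Schwarz inequality,
\begin{align*}
\sum_{i,i'=1}^m\|W_iW_{i'}^T\|_\HS^2&=\Big\|\sum_iW_i^TW_i\Big\|_\HS^2=\Big\|\sum_j\lambda(H_j)^TQ^TQ\,\lambda(H_j)\Big\|_\HS^2\\
&\le4n\Big(\sum_j\|H_j*\check H_j\|\Big)^2\le4C_0J^2\eps^2n^3.
\end{align*}

Put each index into $I$ independently with probability $1/J$. The expectation of
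\[
\|M_1M_1^T\|_\HS^2=\sum_{i,i'\in I}\|W_iW_{i'}^T\|_\HS^2
\]
is then at most
\[
\frac nJ\cdot16C_0J\eps^2n^2+\frac1{J^2}\cdot4C_0J^2\eps^2n^3=20C_0\eps^2n^3.
\]
Also $m/(2J)\le|I|\le2m/J$ with probability $1-o(1)$. By Markov's inequality we can fix an $I$ in this range with $\|M_1M_1^T\|_\HS^2\le40C_0\eps^2n^3$. Since $M_0=M_1P$, we obtain
\begin{equation}\label{eq.s4}
\|M_0^TM_0\|_\HS^2=\|M_0M_0^T\|_\HS^2\le40C_0\eps^2n^3.
\end{equation}

On the other hand, (ii) and (iii) give
\begin{gather*}
\|M_0\|_\HS^2\ge c_0|I|J\eps n\ge\tfrac12c_0\kappa\eps n^2,\\
\|M-M_0\|_\HS^2\le4|I|\sum_j\|K_j-H_j\|^2\le\tfrac14\|M_0\|_\HS^2.
\end{gather*}
Let $\Pi$ be the orthogonal projection onto the row space of $M$. Then $M_0(1-\Pi)=(M_0-M)(1-\Pi)$, and so
\[
\tfrac34\|M_0\|_\HS^2\le\|M_0\Pi\|_\HS^2=\tr(\Pi M_0^TM_0)\le\sqrt{\rank M}\;\|M_0^TM_0\|_\HS.
\]
Together with \eqref{eq.s4}, this proves \eqref{eq.rank} with $c_3=(3c_0\kappa/8)^2/(40C_0)$.

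\medskip\noindent
{\bf (3) Counting.}

The row space of $M$ is a subspace of $V$ determined by the tuple $(K_j)_j$ and the pairs $(x_i,y_i)$, $i\in I$. By (iv) there are $e^{o(n)}$ possibilities for the tuple. There are at most $(n^2+1)^{2n/J}=e^{o(n)}$ possibilities for the pairs.

So each $s$ considered in (2) lies in one of $e^{o(n)}$ fixed subspaces of $V$, all of codimension at least $c_3n$. By (P4), these $s$ have total probability at most $2^{-c_3n}e^{o(n)}\le\theta_n/2$. Adding the exceptional set of Theorem \ref{th.sparse}, the crowded $s$ have probability at most $\theta_n$. Step (1) finishes the proof.
\end{proof}

\subsection{Quantum symmetry}

In the undirected model it remains to identify the Schur rings that Theorem \ref{th.coh} produces. The exceptional groups are the ones familiar from the classical theory \cite{bg}. As before, $e_g=\delta_g+\delta_{g^{-1}}$.

\begin{lemma}\label{le.sym}
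If a Schur ring $\cA\ne\bR^\Gamma$ contains all symmetric functions, then $\Gamma$ is abelian or of dicyclic type.
\end{lemma}
\begin{proof}
The set $A=\{a\mid\delta_a\in\cA\}$ is a proper subgroup containing all involutions. The class of any $x\notin A$ is the two-element set $\{x,x^{-1}\}$.

Let $a\in A$ and $x\notin A$. Since $\delta_a*e_x\in\cA$, the set $\{ax,ax^{-1}\}$ is the class of $ax$. Thus $(ax)^{-1}=ax^{-1}$, which says that conjugation by $x$ inverts $a$. So every element outside $A$ inverts $A$, and $A$ is abelian.

Suppose that $A$ has an element of order greater than two. The product of two elements outside $A$ centralizes $A$, so it cannot invert $A$ and must belong to it. Hence $A$ has index two. For $t\notin A$, the element $t^2\ne1$ is both centralized and inverted by $t$, so $t$ has order four. Thus $\Gamma$ is of dicyclic type.

Otherwise $A=\{a\mid a^2=1\}$, and this subgroup is central. All functions in $\cA$ are then symmetric, so
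\[
e_x*e_y=(e_x*e_y)^{\vee}=e_y*e_x\qquad\text{for all }x,y.
\]
Suppose that $xy\ne yx$. Then $xy$ is one of $y^{-1}x$, $yx^{-1}$, $y^{-1}x^{-1}$. The last option would make $xy$ central, which is impossible. So of any two non-commuting elements, one inverts the other.

Say $xyx^{-1}=y^{-1}$, and apply this to the pair $x,xy$. If $x$ inverts $xy$ we find $y^2=x^{-2}$, and if $xy$ inverts $x$ we find $y^2=x^2$. In either case $x$ both centralizes and inverts $y^2$. Hence $x^2=y^2$, both elements have order four, and each inverts the other.

It follows that every subgroup of $\Gamma$ is normal and every non-central element has order four. By the Dedekind--Baer classification of groups whose subgroups are all normal, $\Gamma$ is abelian or isomorphic to $Q_8\times\bZ_2^m$. The latter is of dicyclic type.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.q-init}]
Let $u$ be a magic unitary commuting with the adjacency matrix of $\Cay(\Gamma,S)$. By Lemma \ref{le.magic} it commutes with $\lambda(\cA(S))$.

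\medskip\noindent
{\bf (a) and (b).} By Theorem \ref{th.coh} and Lemma \ref{le.sym}, we have $\cA(S)=\bR^\Gamma$ outside the stated exceptional sets. Commutation with $\lambda(\delta_g)$ reads $u_{xg,yg}=u_{xy}$. So every entry of $u$ occurs in a single row, and the entries commute. The permutation matrices satisfying this relation are exactly the left translations.

\medskip\noindent
{\bf (c).} Write $\Gamma$ additively. By Theorem \ref{th.coh} we may assume that $\cA(S)$ contains every $e_g$. If $2\Gamma=0$ then $\cA(S)=\bR^\Gamma$ and we conclude as above, so assume $2\Gamma\ne0$. By Lemma \ref{le.magic},
\[
u_{xx'}u_{yy'}=0\qquad\text{unless }y-x=\pm(y'-x').
\]
We prove commutativity by examining triple products, as in \cite{sch-dt}.

Fix $x'$ and $z\ne x$, and let $R$ be the matrix with entries $R_{yy'}=u_{zx'}u_{yy'}u_{xx'}$. It commutes with every $\lambda(e_g)$. Its row $R_y$ can be non-zero only if $y-z=\pm(y-x)$, that is, only if $y$ belongs to $C=\{y\mid2y=x+z\}$.

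Let $y\in C$ and $2g\ne0$. Then $y+g\notin C$, so comparing the rows of $\lambda(e_g)R$ and $R\lambda(e_g)$ indexed by $y+g$ gives
\[
R_y=-R_{y+2g}.
\]
If $4g\ne0$ for some $g$, then $y+2g\notin C$ and hence $R_y=0$. Otherwise $2\Gamma$ is an elementary abelian $2$-group and $C+2\Gamma=C$. Since $\Gamma$ is not of the form $\bZ_4\times\bZ_2^m$, there are distinct non-zero $a,b\in2\Gamma$. Then
\[
R_y=-R_{y+a}=R_{y+a+b}=-R_y.
\]
So $R=0$ in all cases. Summing over $z\ne x$ gives $u_{yy'}u_{xx'}=u_{xx'}u_{yy'}u_{xx'}$. The right hand side is self-adjoint, so the entries of $u$ commute.

Finally, an automorphism $\varphi$ fixing $0$ satisfies $\varphi(y)-\varphi(x)=\pm(y-x)$, and in particular $\varphi(y)=\pm y$. If $\varphi(a)=a$ and $\varphi(b)=-b$, then $a+b=\pm(a-b)$, so $2a=0$ or $2b=0$. Hence $\varphi=\pm\mathrm{id}$. Conversely, all maps $x\mapsto a\pm x$ are automorphisms.

\medskip\noindent
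{\bf (d).} Let $A$ and $t$ be as in the definition of dicyclic type. The element $z=t^2\in A$ is a central involution, and $x^{-1}=zx$ for every $x\notin A$. So if $S$ is symmetric, then $S\setminus A$ is invariant under multiplication by $z$.

Multiplication by $z$ on $A$, extended by the identity, is therefore a graph automorphism. So is multiplication by $z$ on $\Gamma\setminus A$. Let $\alpha$ and $\beta$ be their permutation matrices. The two automorphisms are non-trivial and have disjoint supports, so the construction of \cite{sch-fc} applies. For any projections $p,q$, the matrix
\[
I\otimes1+(\alpha-I)\otimes p+(\beta-I)\otimes q
\]
is a magic unitary commuting with the adjacency matrix. It has $p$ and $q$ among its entries, and these need not commute.
\end{proof}

We can now drop the reference to a particular group.

\begin{corollary}\label{cor.unl}
For large $n$, at most a proportion $\sqrt{\theta_n}$ of the isomorphism classes of Cayley graphs on $n$ vertices have quantum symmetry. The same holds for Cayley digraphs.
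\end{corollary}
\begin{proof}
We treat graphs. The argument for digraphs is the same, without the exceptional groups.

Let $\Gamma$ range over representatives of the groups of order $n$, and $S$ over the symmetric subsets of $\Gamma\setminus\{1\}$. Let $\Sigma'$ be the number of pairs $(\Gamma,S)$ with $\Gamma$ of dicyclic type, and $\Sigma$ the number of all other pairs. A given group contributes $2^{(n+\iota)/2-1}$ pairs, where $\iota$ is the number of solutions of $x^2=1$.

A group of dicyclic type is determined by $A$ and $t^2\in A$, so there are at most $n^2$ of them. For such a group $\iota\le n/4$, except that $\iota=n/2$ for $\bZ_4\times\bZ_2^m$. The dihedral group of order $n$ has $\iota>n/2$, and an elementary abelian $2$-group has $\iota=n$. Comparing with these gives $\Sigma'\le n^22^{-n/8}\Sigma$.

By Theorem \ref{th.q-init}, at most $\theta_n\Sigma+\Sigma'$ pairs give graphs with quantum symmetry, and at least $(1-\theta_n)\Sigma$ pairs give graphs $X$ with $|\Aut(X)|\le2n$.

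Each such $X$ arises from at most $(2n)^{\log_2n}$ pairs. To see this, fix a vertex $o$ of $X$, and for each $\Gamma$ a generating tuple of length $\lfloor\log_2n\rfloor$. An isomorphism $\Cay(\Gamma,S)\to X$ taking $1$ to $o$ embeds $\Gamma$ into $\Aut(X)$, and the image of the tuple determines both $\Gamma$ and $S$.

The proportion in question is therefore at most $2(2n)^{\log_2n}(\theta_n+n^22^{-n/8})$. This is less than $\sqrt{\theta_n}$ for large $n$.
\end{proof}

\begin{remark}
We do not know whether $\theta_n$ can be replaced by $e^{-cn}$, and we have not optimized the power of the logarithm. The method also needs a regular group of automorphisms. It does not decide whether \eqref{eq.princ} remains true for the class of all vertex-transitive graphs.
\end{remark}

\subsection{Quantum isomorphism}

Two digraphs $X$ and $Y$ are \emph{quantum isomorphic} if their adjacency matrices satisfy $A_Yu=uA_X$ for some magic unitary $u$. In general this is weaker than isomorphism \cite{lmr}. The following applies to all but a proportion $\theta_n$ of the connection sets in parts (a) and (b) of Theorem \ref{th.q-init}.

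\begin{proposition}
If $\cA(S)=\bR^\Gamma$, then every digraph $Y$ quantum isomorphic to $X=\Cay(\Gamma,S)$ is isomorphic to $X$.
\end{proposition}
\begin{proof}
Let $A_Yu=uA_X$. By Lemma \ref{le.magic}, for every $A$ in the coherent algebra of $X$ there is a real matrix $B$ with $Bu=uA$. It is unique because $u$ is unitary. The map $A\mapsto B$ is linear, and preserves transposition, both products, the identity and the all-ones matrix.

Let $B_g$ be the image of $\lambda(\delta_g)$. It is orthogonal and has entries in $\{0,1\}$, so it is a permutation matrix. Moreover $B_gB_h=B_{gh}$, the sum of all the $B_g$ is the all-ones matrix, and $A_Y=\sum_{g\in S}B_g$.

Fix a vertex $o$ of $Y$ and define $y_g$ by $(B_g)_{o,y_g}=1$. Then $g\mapsto y_g$ is a bijection, and $(B_h)_{y_g,y_{gh}}=1$ for all $g,h$. It is therefore an isomorphism $X\to Y$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bg} L.~Babai and C.~D. Godsil, On the automorphism groups of almost all Cayley graphs, \emph{European J. Combin.} 3 (1982), 9--15.

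\bibitem{br} P.~Baldi and Y.~Rinott, On normal approximations of distributions in terms of dependency graphs, \emph{Ann. Probab.} 17 (1989), 1646--1650.

\bibitem{ban} T.~Banica, Quantum automorphism groups of homogeneous graphs, \emph{J. Funct. Anal.} 224 (2005), 243--280.

\bibitem{bb} T.~Banica and J.~Bichon, Quantum automorphism groups of vertex-transitive graphs of order $\le11$, arXiv:math/0601758.

\bibitem{bbc} T.~Banica, J.~Bichon and G.~Chenevier, Graphs having no quantum symmetry, arXiv:math/0605257.

\bibitem{chi} A.~Chirvasitu, Generic quantum metric rigidity, arXiv preprint, 2018.

\bibitem{drs} J.~van Dobben de Bruyn, D.~E. Roberson and S.~Schmidt, Asymmetric graphs with quantum symmetry, arXiv preprint, 2023.

\bibitem{dsv} E.~Dobson, P.~Spiga and G.~Verret, Cayley graphs on abelian groups, \emph{Combinatorica} 36 (2016), 371--393.

\bibitem{hig} D.~G. Higman, Coherent algebras, \emph{Linear Algebra Appl.} 93 (1987), 209--239.

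\bibitem{lmr} M.~Lupini, L.~Man\v{c}inska and D.~E. Roberson, Nonlocal games and quantum permutation groups, \emph{J. Funct. Anal.} 279 (2020), 108592.

\bibitem{mar} M.~F. Marashdeh, Two-basepoint Terwilliger algebras and the quantum symmetry of prime-order circulants, arXiv:2609.00462.

\bibitem{mcd} C.~McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics, 1989}, Cambridge University Press, 148--188.

\bibitem{ms} J.~Morris and P.~Spiga, Asymptotic enumeration of Cayley digraphs, \emph{Israel J. Math.} 242 (2021), 401--459.

\bibitem{msv} J.~Morris, P.~Spiga and G.~Verret, Automorphisms of Cayley graphs on generalised dicyclic groups, \emph{European J. Combin.} 43 (2015), 68--81.

\bibitem{odl} A.~M. Odlyzko, On subspaces spanned by random selections of $\pm1$ vectors, \emph{J. Combin. Theory Ser. A} 47 (1988), 124--133.

\bibitem{sch-dt} S.~Schmidt, On the quantum symmetry of distance-transitive graphs, \emph{Adv. Math.} 368 (2020), 107150.

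\bibitem{sch-fc} S.~Schmidt, Quantum automorphisms of folded cube graphs, \emph{Ann. Inst. Fourier} 70 (2020), 949--970.

\bibitem{tro} J.~A. Tropp, User-friendly tail bounds for sums of random matrices, \emph{Found. Comput. Math.} 12 (2012), 389--434.

\bibitem{vz} O.~Verbitsky and M.~Zhukovskii, Canonization of a random circulant graph by counting walks, in \emph{WALCOM 2024}, Lecture Notes in Computer Science, Springer.

\bibitem{wie} H.~Wielandt, \emph{Finite Permutation Groups}, Academic Press, 1964.

\bibitem{xz} B.~Xia and S.~Zheng, Asymptotic enumeration of graphical regular representations, \emph{Proc. London Math. Soc.} 127 (2023), 1424--1450.

\end{thebibliography}

\end{document}
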